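\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vth}{\vartheta}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title[Stable solutions of semilinear one-phase problems]{Stable solutions of semilinear one-phase problems are one-dimensional up to dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

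\begin{abstract}
We consider nonnegative entire solutions of the combustion equation $\Delta u=\frac12\beta(u)$, where $\beta$ is a bump function. Audrito and Serra proved that energy minimizers are one-dimensional in $\RR^N$ for $N\le4$. We prove that all \emph{stable} solutions are one-dimensional for $N\le 6$, provided $\beta$ is positive inside its support and monotone near the right endpoint. For such $\beta$ this settles the stable conjecture of Fern\'andez-Real and Ros-Oton. We deduce that monotone solutions are one-dimensional for $N\le7$, with no condition on their limits.

The proof takes as input the recent classification of stable solutions of Bernoulli's problem. Its main step rules out two interfaces which attract each other across the unburnt region.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with nonnegative critical points, in the whole of $\RR^N$, of the energy
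\[
\EE(u,\Omega):=\int_\Omega|\nabla u|^2+\Phi(u)\,dx,\qquad \Phi(t):=\int_0^{t_+}\beta .
\]
As in \cite{AS}, the function $\beta\in C_c^\infty([0,\infty))$ satisfies
\begin{equation}\label{H1}
\beta\ge0,\qquad\beta(0)=0,\qquad\beta'(0)>0,\qquad\textstyle\int_0^\infty\beta=1 .
\end{equation}
We put $f:=\beta/2$, $\kappa:=\sqrt{f'(0)}$ and $\vth:=\max(\operatorname{supp}\beta)$. For the results on stable solutions we also ask that
\begin{equation}\label{H2}
\beta>0\ \text{ in }(0,\vth),\qquad \beta\ \text{ is nonincreasing in a neighbourhood of }\vth .
\end{equation}
The Euler--Lagrange equation is
\begin{equation}\label{eq}
\Delta u=f(u),\qquad u\ge0\qquad\text{in }\RR^N,
\end{equation}
a classical model of flame propagation (see \cite[Chapter 1]{CS}). Its basic solutions are the planar fronts
\begin{equation}\label{front}
u(x)=v(e\cdot x-l),\qquad\text{where}\quad v'=\sqrt{\Phi(v)},\quad v(\vth)=\vth,\quad e\in\Sf^{N-1},\quad l\in\RR .
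\end{equation}

\subsection*{The limiting free boundary problem}
At large scales \eqref{eq} is approximated by Bernoulli's problem
\begin{equation}\label{bern}
U\ge0,\qquad\Delta U=0\ \text{ in }\{U>0\},\qquad|\nabla U|=1\ \text{ on }\partial\{U>0\}.
\end{equation}
A solution of \eqref{bern} is \emph{classical} in an open set $D$ if, in $D$, the set $\{U>0\}$ lies locally on one side of a smooth hypersurface and $U$ is smooth up to it. It is \emph{stable} in $D$ if moreover
\begin{equation}\label{Q0}
Q_0(\xi):=\int_{\{U>0\}}|\nabla\xi|^2-\int_{\partial\{U>0\}}H\xi^2\ge0\qquad\text{for all }\xi\in C_c^\infty(D),
\end{equation}
where $H:=-\partial_{\nu\nu}U$ and $\nu:=\nabla U$. These solutions have recently been classified.

\begin{thm}[\cite{CJK,JS,OAI} and \cite{CFFS,FS,LZ}]\label{thm:bern}
Let $2\le d\le 6$.

\emph{(i)} If $U\not\equiv0$ is $1$-homogeneous in $\RR^d$ and is a classical stable solution in $\RR^d\setminus\{0\}$, then $U=(e\cdot x)_+$ for some $e\in\Sf^{d-1}$.

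\emph{(ii)} A classical stable solution in $\RR^d$ is a constant, or $(e\cdot x-l)_+$, or $(e\cdot x-l)_++(l'-e\cdot x)_+$ with $l'<l$.
\end{thm}

Part (i) is due to Caffarelli, Jerison and Kenig for $d=3$ and to Jerison and Savin for $d=4$. For $d=5,6$ it comes from the preprint \cite{OAI}; the form above is \cite[Theorem 3]{F}. Part (ii) is due to Chan, Fern\'andez-Real, Figalli and Serra for $d=3$, to Fern\'andez-Real and Serra for $d=4$, and to Long and Zhou for $d=5,6$; see \cite[Corollary 1.2]{LZ}. Both parts fail for $d=7$ \cite{DJ,LZ}.

\subsection*{Solutions and stability}
We use the following terminology.

\begin{defn}
A \emph{solution} is a smooth function satisfying \eqref{eq}. It is \emph{trivial} if it is a constant or a planar front \eqref{front}. It is \emph{stable} if
\[
Q(\xi):=\int_{\RR^N}|\nabla\xi|^2+f'(u)\xi^2\ge0\qquad\text{for all compactly supported Lipschitz }\xi .
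\]
\end{defn}

A solution is either positive or identically zero. Minimizers of $\EE$ under compactly supported perturbations are stable, and so are solutions with $\partial_Nu>0$.

\subsection*{The stable conjecture}
Audrito and Serra \cite{AS} showed that positive minimizers are trivial when $N\le4$. With Theorem \ref{thm:bern}(i), their proof now covers $N\le6$. It rests on the main theorem of their paper, which holds in every dimension.

\begin{thm}[{\cite[Theorem 1.4]{AS}}]\label{thm:AS}
Assume \eqref{H1}. There are $0<\vth_1<\vth_2$, depending only on $\beta$, with the following property. A positive solution $u$ is a planar front whenever, for some $e\in\Sf^{N-1}$, $R_k\uparrow\infty$ and $\delta_k\downarrow0$, one has in $B_{R_k}$
\begin{gather}
|u-(e\cdot x)_+|\le\delta_kR_k,\label{AS1}\\
\{e\cdot x\le-\delta_kR_k\}\subset\{u\le\vth_1\}\subset\{u\le\vth_2\}\subset\{e\cdot x\le\delta_kR_k\}.\label{AS2}
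\end{gather}
\end{thm}

Fern\'andez-Real and Ros-Oton had conjectured the result for minimizers, and also the following stronger one (see also \cite[Section 1]{K}).

\begin{conj}[\cite{FR}]\label{conj}
For $N\le4$, every stable solution is one-dimensional.
\end{conj}

This is known for $N=2$ \cite{FV}, and for axially symmetric solutions when $N\le5$ \cite{FR}. Kamburov \cite{K} proved it, below the first dimension with a singular stable cone, for solutions whose unburnt region has uniformly positive density along the interface. That hypothesis excludes from the start the degenerate blow-down $0$ and the wedges $\alpha|x_N|$. To our knowledge, the conjecture itself was open for both $N=3$ and $N=4$.

\subsection*{New results}
Our main theorem needs no minimality, symmetry, density or growth assumption.

\begin{thm}\label{thm:main}
Assume \eqref{H1}--\eqref{H2} and let $N\le6$. Every stable solution of \eqref{eq} is a constant or a planar front. In particular, Conjecture \ref{conj} holds for these nonlinearities.
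\end{thm}

Along the way we find that the second hypothesis of Theorem \ref{thm:AS} can be dropped.

\begin{prop}\label{prop:flat}
Assume only \eqref{H1} and let $N\ge2$. Every solution satisfying \eqref{AS1} is a planar front.
\end{prop}

We also obtain the analogue of De Giorgi's conjecture. Engelstein, Fern\'andez-Real and Yu \cite{EFY} proved it, up to the first dimension with a singular minimizing cone, under the additional conditions that $u\to0$ as $x_N\to-\infty$ and $u\to\infty$ as $x_N\to+\infty$.

\begin{cor}\label{cor:mono}
Assume \eqref{H1}--\eqref{H2} and let $N\le7$. Every solution with $\partial_Nu>0$ is a planar front.
\end{cor}

\section{Overview of the proofs and organization of the paper}

The central object is the \emph{Modica deficit}
\[
P:=\Phi(u)-|\nabla u|^2,
\]
which vanishes on planar fronts. In Section \ref{sec:basic} we check that $P\ge0$ and deduce a density estimate valid for all solutions. Proposition \ref{prop:flat} follows at once.

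In Section \ref{sec:bd} we show that the blow-downs of a nonconstant stable solution, with arbitrary centres, are nondegenerate and flat. This is where Theorem \ref{thm:bern} is used. By Proposition \ref{prop:flat}, it remains to exclude solutions asymptotic to the wedge $|x_N|$.

Theorem \ref{thm:bern} does not exclude them, because the wedge is a limit of the stable solutions $(|x_N|-l)_+$ of \eqref{bern}. Moreover, two disjoint free boundaries in \eqref{bern} do not interact, whereas two interfaces of \eqref{eq} at distance $\ell$ attract each other with a force $P\approx e^{-\kappa\ell}$. Formally, $-\kappa\ell$ then solves a Gelfand equation for the half-Laplacian in $\RR^{N-1}$, of the type studied in \cite{HY}. This is the counterpart of the Toda system in the work of Wang and Wei \cite{WW} on the Allen--Cahn equation. The idea of playing stability against the logarithmic separation of sheets comes from that setting; see also \cite{CFFFS,LLW}.

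We never derive the reduced equation. Instead, in Section \ref{sec:decay} we prove a pointwise bound for the Hessian by $P^{3/4}$, and a form of the stability inequality which is linear in $P$ and has the sharp constant $\kappa$. In Section \ref{sec:proof} we use them to estimate the quantity $2R-u(Re_N)-u(-Re_N)$, which measures the mean distance between the two interfaces at scale $R$. We find
\begin{equation}\label{twosided}
\Big(\frac1\kappa-o(1)\Big)\log R\ \le\ 2R-u(Re_N)-u(-Re_N)\ \le\ \Big(\frac N{8\kappa}+o(1)\Big)\log R .
\end{equation}
The left inequality says that stable interfaces must be far apart. The right one limits how fast they can bend away from each other. The two are incompatible when $N<8$.

\begin{rem}\normalfont
Hypothesis \eqref{H2} is not made in \cite{AS}. Its first half is needed for Theorem \ref{thm:main} as stated, since a zero of $\beta$ in $(0,\vth)$ produces monotone one-dimensional solutions other than \eqref{front}. Its second half is used only in the proof of Proposition \ref{prop:bd}, to exclude sublinear growth, and we do not know whether it can be removed. Theorem \ref{thm:main} in dimension $N\ge3$ uses Theorem \ref{thm:bern} only for $d\le N$. Thus the 2026 preprint \cite{FS} enters only for $N\ge4$, and the 2026 preprints \cite{OAI,LZ} only for $N\ge5$. We do not construct counterexamples to Theorem \ref{thm:main} in $\RR^7$.
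\end{rem}

Constants $c,C$ depend on $N$ and $\beta$ and, from Section \ref{sec:bd} on, also on the solution $u$. They never depend on the centres or radii of the balls involved.

\section{Gradient and density estimates}\label{sec:basic}

In this section we assume only \eqref{H1}, and $N\ge2$. Every solution is globally Lipschitz. Indeed, if $u>\vth$ everywhere, then $u$ is harmonic and hence constant. If $u(x_0)\le\vth$, we apply the uniform Lipschitz estimate \cite[Theorem 1.2]{CS} (see \cite[Proposition 4.1]{AS}) to $\vep u(x_0+\cdot/\vep)$ and let $\vep\to0$. So if $u$ is bounded on a set $S$, the translates $u(x+\cdot)$, $x\in S$, are precompact in $C^\infty_{\rm loc}$. We call their accumulation points \emph{limits of $u$ along $S$}.

Direct differentiation gives
\begin{equation}\label{dP}
\nabla P=2(\Delta u\,I-D^2u)\nabla u,\qquad\tfrac12\Delta P=f(u)^2-|D^2u|^2 .
\end{equation}
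The next lemma is Modica's inequality \cite{M}. As $u$ is unbounded we include a proof, following \cite{CGS}.

\begin{lem}\label{lem:modica}
Every solution satisfies $P\ge0$. Consequently
\begin{equation}\label{mass}
|\nabla u|\le1\qquad\text{and}\qquad\int_{B_r(x)}f(u)\le Cr^{N-1}.
\end{equation}
\end{lem}

\begin{proof}
Suppose $m:=\inf P<0$. For small $\epsilon>0$ we have $\inf(P+\epsilon u)<0$, and $u$ is bounded along a minimizing sequence. Hence some limit $\tilde u$ of translates, with deficit $\tilde P\ge m$, attains this infimum at the origin. If $\tilde u(0)>\vth$, then near $0$ the function $\tilde P+\epsilon\tilde u$ is superharmonic, hence constant. By \eqref{dP} this gives $D^2\tilde u=0$, then $\nabla\tilde u=0$ and $\tilde P(0)=1$, which is absurd. So $\tilde u(0)\le\vth$.

Letting $\epsilon\to0$ we obtain a solution, still called $u$, whose deficit attains its minimum $m$. At every minimum point $\nabla u\ne0$. Since $|\nabla u||D^2u|\ge|f(u)\nabla u-\frac12\nabla P|$, \eqref{dP} yields $|\nabla u|^2\Delta P\le2f(u)\nabla u\cdot\nabla P$. By the strong maximum principle $P\equiv m$. Then $|\nabla u|^2\ge|m|$ in $\RR^N$, which is impossible for a function bounded below. The second bound in \eqref{mass} follows from the first by the divergence theorem.
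\end{proof}

We now prove a density estimate in the spirit of \cite{CC}, with Lemma \ref{lem:modica} in place of minimality.

\begin{lem}\label{lem:dens}
For every $\tau>0$ there is $c>0$ such that, if $u$ is a solution and $u(x_0)\ge\tau$, then $\fint_{B_r(x_0)}\Phi(u)\ge c$ for all $r>0$.
\end{lem}

\begin{proof}
We may assume that $x_0=0$ and that $f(t)$ is comparable to $t$ on $[0,\tau]$. Let $w:=\min\{u,\tau\}$, so that $w^2$ is comparable to $\Phi(u)$, and let $V(r):=\int_{B_r}w^2$. Since $|\nabla u|\le Cw$,
\[
\int_{B_r}|\nabla w|^2+wf(u)=\int_{\partial B_r}w\,\partial_ru\le CV'(r).
\]
In $\{u<\tau\}$ we have $w^2\le Cwf(u)$. Hence $\int_{B_r\cap\{u<\tau\}}w^2+\int_{B_r}|\nabla w^2|\le CV'$. The Sobolev inequality for the $BV$ function $w^2\one_{B_r}$ then gives $|\{u\ge\tau\}\cap B_r|\le C(V')^{N/(N-1)}$. Altogether,
\[
V\le C\big(V'+(V')^{N/(N-1)}\big).
\]
For $r\le1$ we have $V(r)\ge cr^N$ by \eqref{mass}. So $V'\ge cV^{(N-1)/N}$ for $r\ge1$, and the lemma follows by integration.
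\end{proof}

\begin{defn}
A pair $(U,\chi)$ is a \emph{blow-down} of $u$ if there are $x_j\in\RR^N$ and $r_j\to\infty$ such that
\[
u_j:=\frac{u(x_j+r_j\,\cdot)}{r_j}\to U\ \text{ locally uniformly},\qquad\chi_j:=\Phi(u(x_j+r_j\,\cdot))\to\chi\ \text{ in }L^1_{\rm loc}.
\]
\end{defn}

Such pairs go back to Weiss \cite{W2}; see also \cite{KW}. By \eqref{mass}, $|\nabla\chi_j|\le2\Delta u_j$ is bounded in $L^1_{\rm loc}$. So a subsequence converges whenever $u(x_j)/r_j$ is bounded. Testing the locally bounded measures $\Delta(u_j-U)$ against $(u_j-U)$ times a cutoff shows that $u_j\to U$ in $H^1_{\rm loc}$. In the same way, any sequence of blow-downs with $U(0)$ bounded is precompact in these topologies. Translations, dilations and (by a diagonal argument) limits of blow-downs are blow-downs.

The function $U$ is subharmonic and $1$-Lipschitz. In $\{U>0\}$ it is harmonic, the convergence is locally smooth, and $\chi=1$. Lemma \ref{lem:dens} gives
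\begin{equation}\label{dens}
\fint_{B_r(x)}\chi\ge c\qquad\text{for all }x\in\overline{\{U>0\}},\ r>0 .
\end{equation}
The tensor $(|\nabla u|^2+\Phi(u))I-2\nabla u\otimes\nabla u$ is divergence free, so in the limit
\begin{equation}\label{stat}
\operatorname{div}\big[(|\nabla U|^2+\chi)I-2\nabla U\otimes\nabla U\big]=0 .
\end{equation}
In particular,
\begin{equation}\label{oneD}
\text{if $U$ depends on only one variable in a ball, then $\chi-|\nabla U|^2$ is constant there.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Take a blow-down with centre $0$ along a subsequence of $R_k$. Then $U=(e\cdot x)_+$ in $B_1$, and by \eqref{oneD} $\chi=0$ in $B_1\cap\{e\cdot x<0\}$. Fix $\delta\in(0,\frac12)$. By Lemma \ref{lem:dens} with $\tau=\vth_1$ and $r=\delta R_k$, we have $u<\vth_1$ in $B_{R_k/2}\cap\{e\cdot x\le-\delta R_k\}$ for large $k$. By \eqref{AS1}, $u>\vth_2$ in $B_{R_k/2}\cap\{e\cdot x>\delta R_k\}$ for large $k$. Since $\delta$ is arbitrary, Theorem \ref{thm:AS} applies with the radii $R_k/2$ and a new sequence $\delta_k\downarrow0$.
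\end{proof}

\section{Blow-downs of stable solutions}\label{sec:bd}

From now on we assume \eqref{H1}--\eqref{H2}. The goal of this section is the following result.

\begin{prop}\label{prop:bd}
Let $3\le N\le6$ and let $u$ be a nonconstant stable solution. Then every blow-down of $u$ is \emph{flat}, that is: $\chi=\one_{\{U>0\}}$, and $U$ is the sum of zero, one or two functions of the form $(e\cdot x-l)_+$, $|e|=1$, with disjoint positivity sets.
\end{prop}

Let $E$ be $\RR^N$ or a hyperplane through the origin, and let $\nabla_Eu$ be the projection of $\nabla u$ on $E$. Set $\cA_E:=|\nabla_Eu|\,\big|D(\nabla_Eu/|\nabla_Eu|)\big|$ where $\nabla_Eu\ne0$, and $\cA_E:=0$ elsewhere. We write $\cA$ when $E=\RR^N$. Each derivative of $u$ solves the linearized equation, so $Q(\eta\,\partial_eu)=\int(\partial_eu)^2|\nabla\eta|^2$. Summing over an orthonormal basis of $E$ gives the Sternberg--Zumbrun identity \cite{SZ}
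\begin{equation}\label{SZ}
Q(|\nabla_Eu|\eta)=\int|\nabla_Eu|^2|\nabla\eta|^2-\cA_E^2\eta^2 .
\end{equation}
In a frame adapted to $\nabla u$, the quantity $\cA$ controls every entry of $D^2u$ except the normal--normal one. Hence, by \eqref{dP} and \eqref{SZ}, a stable solution satisfies
\begin{equation}\label{A}
|\nabla P|\le C|\nabla u|\cA,\qquad|D^2u|\le C\cA\ \text{ a.e. in }\{u\ge\vth\},\qquad\int_{B_R(x)}\cA^2\le CR^{N-2}.
\end{equation}

The next lemma counts the points near which $u$ is far from trivial. The use of a projected gradient for this purpose is taken from the neck estimates for \eqref{bern} in \cite{FS,LZ}.

\begin{lem}\label{lem:count}
Let $u$ be a stable solution, bounded on a measurable set $S$. Assume that no limit of $u$ along $S$ is trivial. Then there is $C=C(S,E)$ such that
\[
|S\cap B_R(x)|\le CR^{-2}\int_{B_{3R}(x)}|\nabla_Eu|^2\qquad\text{for all }x\in\RR^N,\ R\ge1 .
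\]
\end{lem}

\begin{proof}
By Fubini's theorem and \eqref{SZ}, it suffices to show that $\inf_{y\in S}\int_{B_1(y)}\cA_E^2>0$. If not, some limit $\tilde u$ along $S$ has $\cA_E=0$ in $B_1$. Then in some ball $\nabla_E\tilde u$ takes values in a fixed line. By unique continuation for the linearized equation, $\tilde u$ depends on at most two variables. Stability passes to limits and, using product test functions, to lower-dimensional factors. In $\RR^2$, \eqref{SZ} with a logarithmic cutoff gives $\cA\equiv0$. Thus $\tilde u$ is a stable solution of one variable.

For cutoffs $\eta_R$ at scale $R$ we have $Q(|\tilde u'|\eta_R)\to0$. By the Cauchy--Schwarz inequality for the nonnegative form $Q$, the function $|\tilde u'|$ solves the linearized equation. So it is identically zero or positive. In the second case $\tilde u$ tends, at one end of $\RR$, to a zero of $f$. This zero is less than $\vth$, because $\tilde u$ is not affine, and so it is $0$ by \eqref{H2}. Hence $(\tilde u')^2=\Phi(\tilde u)$. In both cases $\tilde u$ is trivial, a contradiction.
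\end{proof}

Note that a trivial solution has $P\equiv0$, unless it is a constant $\ge\vth$, in which case $P\equiv1$.

\begin{lem}\label{lem:bd}
Let $3\le N\le6$ and let $u$ be stable. Every blow-down of $u$ is either flat or \emph{degenerate}, the latter meaning that $U$ is constant and $\chi\equiv1$.
\end{lem}

\begin{proof}
By \eqref{H2}, $\Phi(1-\Phi)\le\delta+C_\delta f$ for every $\delta>0$. So \eqref{mass} gives $\chi\in\{0,1\}$ a.e. If $U$ has no zeros, it is harmonic and the pair is degenerate. Assume that $U$ has zeros.

\smallskip
\emph{Step 1: Weiss' formula.} From \eqref{stat} and $U\Delta U=0$ we obtain, for a.e. $r$ and any centre,
\[
\int_{B_r}(N-2)|\nabla U|^2+N\chi=r\int_{\partial B_r}|\nabla U|^2+\chi-2(\partial_rU)^2,\qquad\int_{B_r}|\nabla U|^2=\int_{\partial B_r}U\partial_rU .
\]
As in \cite{W1}, it follows that
\[
W(x,r):=\fint_{B_r(x)}\big(|\nabla U|^2+\chi\big)-\frac N{r^2}\fint_{\partial B_r(x)}U^2
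\quad\text{satisfies}\quad
\partial_rW=\frac{2N}r\fint_{\partial B_r(x)}\Big(\partial_rU-\frac Ur\Big)^2 .
\]
If $W(x,\cdot)$ is constant, then $U$ is $1$-homogeneous about $x$ and $W(x,r)=\fint_{B_r(x)}\chi$. This applies to the limits of dilations of $(U,\chi)$ at infinity, so $W\le1$. It also applies to the limits of dilations at a zero $x$ of $U$, which we call \emph{tangent pairs}. For these, $W(0,\cdot)\equiv\Theta(x):=W(x,0^+)$. Finally, $W(x,\infty)$ does not depend on $x$, because $U$ is Lipschitz and $\chi$ is bounded.

\smallskip
\emph{Step 2: Zeros of density one} (compare \cite[Lemma 4.4]{CFFS}). Suppose $\Theta(x)=1$ at some zero $x$. Then $W(x,\cdot)\equiv1$, so $\chi\equiv1$. Hence $\Theta=1$ at every zero, and $U$ is homogeneous about each of its zeros. Therefore $\{U=0\}$ is an affine subspace along which $U$ is invariant. It cannot have codimension $2$ or more, as it would be removable and $U$ would be harmonic. By \eqref{oneD}, $U=\alpha|e\cdot x-l|$ with $\alpha\in[0,1]$.

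Suppose $0<\alpha<1$. The functions $P_j:=\chi_j-|\nabla u_j|^2$ converge to $1-\alpha^2$ in $L^1_{\rm loc}$, and are bounded in $H^1_{\rm loc}$ by \eqref{A}. Choose $k\in C_c^\infty((0,1))$ with $k(1-\alpha^2)=1$. Then $k(P_j)\rightharpoonup1$ in $H^1_{\rm loc}$, and for $\phi\in C_c^\infty(\RR^N)$
\[
\int\phi\,k(P_j)\Delta u_j=-\int\nabla\big(\phi\,k(P_j)\big)\cdot\nabla u_j\longrightarrow2\alpha\int_{\{U=0\}}\phi\,d\mathcal H^{N-1}.
\]
But the left side is $O(1/r_j)$, by Lemma \ref{lem:count} with $S=\{u\le\vth,\ P\in\operatorname{supp}k\}$. So $\alpha\in\{0,1\}$, and the pair is degenerate or flat.

\smallskip
\emph{Step 3: The free boundary condition.} It remains to treat the family $\cB$ of blow-downs which have zeros and satisfy $\Theta<1$ at all of them. A tangent pair at $x$ of an element of $\cB$ has $W(\cdot,\infty)=\Theta(x)<1$, so it belongs to $\cB$. For a pair in $\cB$, in the interior of $\{U=0\}$ the function $\chi$ is locally constant and equal to $\Theta$, hence zero. By \eqref{dens}, a tangent pair at a free boundary point therefore has nonzero first component.

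We claim that if $(V,\chi)\in\cB$ and $V\not\equiv0$ is $1$-homogeneous, then
\begin{equation}\label{half}
\Delta V=0\ \text{ in }\{e\cdot x>0\}\quad\Longrightarrow\quad V=(\pm e\cdot x)_+ .
\end{equation}
Let $\mathcal L:=\Delta_{\Sf^{N-1}}+N-1$. The measure $\mathcal LV\ge0$ vanishes on an open hemisphere and annihilates $e\cdot x\in\ker\mathcal L$. So it is concentrated on the equator $\Sigma$, and
\[
0=\langle\mathcal LV,|e\cdot x|\rangle=\langle\mathcal L|e\cdot x|,V\rangle=2\int_\Sigma V .
\]
Hence $V=\alpha_+(e\cdot x)_++\alpha_-(-e\cdot x)_+$. One slope vanishes, since $\chi\not\equiv1$. The other equals $1$ by \eqref{oneD}. This proves \eqref{half}.

Now let $(U,\chi)\in\cB$. Let $\varphi\in C^2$ vanish at a free boundary point $x$, with $p:=\nabla\varphi(x)\ne0$, and suppose that $\varphi_+$ touches $U$ from below at $x$. A tangent function $V$ at $x$ satisfies $V\ge(p\cdot x)_+$, so it is harmonic in a half-space, and \eqref{half} gives $|p|\le1$. If $\varphi_+$ touches from above, then $V\le(p\cdot x)_+$, and \eqref{half} gives $|p|\ge1$. Thus $U$ is a viscosity solution of \eqref{bern}.

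By De Silva's theorem \cite[Theorem 1.1]{DS} and \cite{KN}, there is $\bar\epsilon(N)>0$ such that a viscosity solution with $0\in\partial\{U>0\}$ and $(x_N-\bar\epsilon)_+\le U\le(x_N+\bar\epsilon)_+$ in $B_1$ is classical near $0$. If $(x_N)_+$ is a tangent function at $x$, suitable dilations of $U$ about $x$ satisfy these inequalities; they vanish in $B_1\cap\{x_N\le-\bar\epsilon/2\}$ because of \eqref{dens}. So $U$ is classical near every point where some $(e\cdot x)_+$ is a tangent function.

\smallskip
\emph{Step 4: Stability.} Suppose that $U$ is classical in $D$, and let $\xi\in C_c^\infty(D)$. In $\{U>0\}$ write $\xi=|\nabla U|\eta+\zeta$. Here $\zeta\in C_c^\infty(\{U>0\})$, and $\eta\in C_c^\infty(D)$ is such that $|\nabla U|>\frac12$ in $\{U>0\}\cap\operatorname{supp}\eta$. By stability and \eqref{SZ}, for large $j$
\[
0\le\int|\nabla u_j|^2|\nabla\eta|^2-\cA[u_j]^2\eta^2+2\nabla(|\nabla u_j|\eta)\cdot\nabla\zeta+|\nabla\zeta|^2 .
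\]
By Fatou's lemma the same inequality holds for $U$, with the integral taken over $\{U>0\}$. There $|\nabla U|\Delta|\nabla U|=\cA[U]^2$ on $\operatorname{supp}\eta$, while $\partial_\nu|\nabla U|=-H$ on the free boundary. An integration by parts shows that the resulting integral is $Q_0(\xi)$. Thus $U$ is stable in $D$.

\smallskip
\emph{Step 5: Dimension reduction.} Suppose $\cB$ contains nonzero homogeneous functions not of the form $(e\cdot x)_+$. Choose one, $V$, whose space $L$ of translation invariances has maximal dimension. A tangent function of $V$ at a free boundary point $y\notin L$ is invariant under $L+\RR y$, so it is of the form $(e\cdot x)_+$. By Steps 3 and 4, $V|_{L^\perp}$ is classical and stable away from the origin. This contradicts \eqref{half} if $\dim L^\perp=1$, and Theorem \ref{thm:bern}(i) otherwise.

Hence every element of $\cB$ is classical and stable in $\RR^N$. By Theorem \ref{thm:bern}(ii) it is flat.
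\end{proof}

To exclude degenerate blow-downs we use the theorem of Cabr\'e, Figalli, Ros-Oton and Serra \cite[Theorem 1.2]{CFRS}. It states that if $N\le9$ and $w\in C^2(B_1)$ is a stable solution of $-\Delta w=\tilde f(w)$, with $\tilde f\ge0$ locally Lipschitz, then
\begin{equation}\label{CFRS}
\|w\|_{C^\alpha(\overline B_{1/2})}\le C\|w\|_{L^1(B_1)},
\end{equation}
where $\alpha>0$ and $C$ depend only on $N$. This applies to $w=-u(R\,\cdot)/m$ for any $R,m>0$.

\begin{proof}[Proof of Proposition \ref{prop:bd}]
The function $\chi-|\nabla U|^2$ equals $0$ for flat pairs and $1$ for degenerate ones. By Lemma \ref{lem:bd} and compactness, there is $R_0$ such that $\fint_{B_R(x)}P\notin[\frac14,\frac34]$ whenever $R\ge\max\{R_0,u(x)\}$. The set of such $(x,R)$ is connected. So either
\begin{equation}\label{quarter}
\fint_{B_R(x)}P<\frac14\qquad\text{whenever }R\ge\max\{R_0,u(x)\},
\end{equation}
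in which case all blow-downs are flat, or all these averages exceed $\frac34$. We assume the latter and seek a contradiction.

By \eqref{H2} there is $t<\vth$ such that $f'\le0$, and hence $1-\Phi\le Cf$, on $[t,\infty)$. Let $S:=\{u<t\}$. A limit of $u$ along $S$ has $P\not\equiv0$ and is not a constant $\ge\vth$. So Lemma \ref{lem:count} applies to $S$.

Let $m(R):=\sup_{B_R}u$. Since $u$ is not constant, \eqref{CFRS} gives $m(R)\to\infty$. Since $m(R)\le u(0)+R$, there is a sequence of radii $R\to\infty$ with $m(100R)\le200\,m(R)$. For these radii write $m=m(R)$. As $u$ is nonnegative and subharmonic,
\[
\int_{B_{50R}}|\nabla u|^2\le Cm^2R^{N-2},\qquad\int_{B_{50R}}f(u)\le CmR^{N-2}.
\]
Then Lemma \ref{lem:count} and \eqref{SZ} give $|S\cap B_{4R}|+\int_{B_{4R}}\cA^2\le Cm^2R^{N-4}$.

Consider the locally Lipschitz function $\omega:=\sqrt{1-P}$. It satisfies $|\nabla u|\le\omega\le1$ and $\omega^2\le|\nabla u|^2+Cf(u)+\one_S$. By \eqref{A}, $|\nabla\omega|\le C\cA$ a.e. Stability implies
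\[
\int|f'(u)|\xi^2\le\int|\nabla\xi|^2+C\int_S\xi^2 .
\]
We take $\xi=\eta$ and then $\xi=\omega\eta$, where $\eta$ is a cutoff between $B_{2R}$ and $B_{4R}$. This gives
\[
\int_{B_{2R}}|f'(u)|\le CR^{N-2},\qquad\int_{B_{2R}}|f'(u)||\nabla u|^2\le Cm^2R^{N-4}.
\]
By the Cauchy--Schwarz inequality, $\int_{B_{2R}}|\nabla\Delta u|\le CmR^{N-3}$.

Hence the functions $w_R:=u(R\,\cdot)/m$ have Laplacians bounded in $W^{1,1}(B_2)\subset L^{N/(N-1)}(B_2)$. By \eqref{CFRS}, a subsequence converges uniformly in $B_2$ to some $w\in W^{2,N/(N-1)}_{\rm loc}(B_2)$, with $w\ge0$, $w(0)=0$ and $\sup_{B_1}w=1$. Since $m\to\infty$, $w$ is harmonic in $\{w>0\}$. Also $D^2w=0$ a.e. in $\{w=0\}$. So $w$ is harmonic in $B_2$, contradicting the strong maximum principle.
\end{proof}

\begin{cor}\label{cor:bd}
Let $u$ be as in Proposition \ref{prop:bd}.

\emph{(i)} $P(x)\to0$ uniformly as $u(x)\to\infty$, and $\fint_{B_R}P\to0$ as $R\to\infty$.

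\emph{(ii)} If $u(x)$ is large enough, then $B_{2u(x)}(x)$ meets $\{u\le\vth\}$.

\emph{(iii)} Lemma \ref{lem:count} applies to $S=\{u\le K,\ P\ge\delta\}$, for all $K,\delta>0$.
\end{cor}

\begin{proof}
A blow-down with $r_j=u(x_j)\to\infty$ is flat and has $U(0)=1$. So $|\nabla U(0)|=1$, and $U$ is not harmonic in $B_2$. This gives (ii) and the first half of (i). The second half holds because $\chi=|\nabla U|^2$ for flat pairs. In (iii), a limit along $S$ has $P\not\equiv0$, and $P\not\equiv1$ by \eqref{quarter}.
\end{proof}

\section{Decay of the Modica deficit}\label{sec:decay}

We use the inverse of the profile as a change of unknown, a standard device for the Allen--Cahn equation (see e.g. \cite{ESS}). Let $\rho:=v'$ and $a:=\rho'/\rho=f(v)/\sqrt{\Phi(v)}$. The functions $a$ and $a'=f'(v)-a^2$ are bounded, $\rho$ is nondecreasing, and
\begin{equation}\label{a}
v(s)=s,\quad\rho(s)=1,\quad a(s)=0\quad\text{for }s\ge\vth;\qquad a(s)\to\kappa,\quad a'(s)\to0\quad\text{as }s\to-\infty .
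\end{equation}
For a positive solution $u$ we set
\[
z:=v^{-1}(u),\qquad q:=1-|\nabla z|^2,\qquad\cD:=\rho^{-2}\operatorname{div}(\rho^2\nabla\,\cdot)=\Delta+2a\nabla z\cdot\nabla .
\]
Here and below, $\rho$, $a$ and the functions $b$, $g$ introduced later are evaluated at $z$. We have $\rho^2=\Phi(u)$ and $P=\rho^2q$, so $0\le q\le1$. In $\{u\ge\vth\}$ we have $z=u$ and $q=P$. Equation \eqref{eq} and its derivatives read
\begin{equation}\label{z}
\Delta z=aq,\qquad\cD(\partial_ez)=a'q\,\partial_ez,\qquad\tfrac12\cD q=-|D^2z|^2-a'q(1-q).
\end{equation}

The first estimate does not use stability. Its point is that the exponent exceeds $\frac12$, so that $|D^2z|^2$ is negligible compared with $q$ when $q$ is small.

\begin{lem}\label{lem:hess}
Let $u$ be a positive solution. For every $K>0$,
\begin{equation}\label{hess}
(1+u)|D^2z|\le C_K\,q^{3/4}\qquad\text{in }\{z\ge-K\}.
\end{equation}
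Moreover, if $u(x)\ge4\vth$, then $P(x)\le CP(y)$ for all $y\in B_{u(x)/8}(x)$.
\end{lem}

\begin{proof}
Fix $x_0$, let $q_0:=q(x_0)$, and choose a unit vector $e$ with $\nabla z(x_0)=|\nabla z(x_0)|e$. Put $x_s:=x_0+se$ and $h:=1-\partial_ez$. Then
\begin{equation}\label{h}
2h=q+|\nabla z-e|^2,\qquad h(x_0)\le q_0,\qquad|\cD h|=|a'q\,\partial_ez|\le Ch .
\end{equation}
So $h\ge0$ satisfies the Harnack inequality. If $q_0=0$, then $h\equiv0$ and $z$ is affine. Assume $q_0>0$.

\smallskip
\emph{Case 1: $u(x_0)\ge2\vth$.} Let $d(s):=u(x_s)-\vth$ and $t:=d(0)$. Since $u$ is $1$-Lipschitz, $u$ and $h$ are harmonic in $B_{d(s)}(x_s)$ when $d(s)>0$. By the Harnack inequality, \eqref{h} and interior estimates,
\begin{equation}\label{int}
\sup_{B_{d(s)/2}(x_s)}P\le Ch(x_s),\qquad|D^2u(x_s)|\le\frac{C\sqrt{h(x_s)}}{d(s)},\qquad|D^2h(x_s)|\le\frac{Ch(x_s)}{d(s)^2}.
\end{equation}
The first bound, with $s=0$ and $x_0=y$, proves the last assertion of the lemma. The second allows us to assume that $q_0$ is small.

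As long as $d(s)\ge s+t/2$, the point $x_0$ lies in $B_{d(s)}(x_s)$, at distance at least $t/2$ from its boundary. The Poisson formula then gives
\[
h(x_s)\le C\,\frac{s+t}t\,q_0 .
\]
Since $d'(s)=1-h(x_s)$, we get $d(s)\ge s+t-Cq_0(s+t)^2/t$. By continuity, these bounds persist for $0\le s\le Lt$, where $L:=cq_0^{-1/2}\ge1$. Now $\partial_eD^2u=-D^2h$, so \eqref{int} yields
\[
t|D^2u(x_0)|\le t|D^2u(x_{Lt})|+t\int_0^{Lt}|D^2h(x_s)|\,ds\le C\sqrt{q_0/L}+Cq_0\log(1+L)\le Cq_0^{3/4}.
\]

\emph{Case 2: $-K\le z(x_0)\le2\vth$.} Let $L:=K+2\vth+1$. In $B_{L+2}(x_0)$ all derivatives of $z$ are bounded in terms of $K$, so we may again assume that $q_0$ is small. By \eqref{h}, the Harnack inequality and gradient estimates, $h+|\nabla h|\le C_Kq_0$ in $B_{L+1}(x_0)$. The same argument in a unit ball gives $|\nabla q(x_0)|\le2|\nabla h(x_0)|\le Cq(x_0)$, and this holds at every point $x_0\in\RR^N$.

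Hence $\|\cD h\|_{C^1(B_{L+1}(x_0))}\le C_Kq_0$. By Schauder estimates, $|D^2h|\le C_Kq_0$ on the segment $[x_0,x_L]$. Moreover $z(x_L)\ge-K+L(1-C_Kq_0)\ge2\vth$ and $q(x_L)\le C_Kq_0$. Using Case 1 at $x_L$,
\[
|D^2z(x_0)|\le|D^2z(x_L)|+C_Kq_0\le C_Kq_0^{3/4}.\qedhere
\]
\end{proof}

Next we rewrite stability as a bound for $P$. Let $g\ge0$ be a smooth function on $\RR$ with $g(s)\le Ce^{-|s|}$ and $\lambda:=\int_\RR g<\kappa$. Define
\[
G(s):=\int_s^\infty g,\qquad b(s):=\frac12-\frac1{\rho(s)^2}\int_{-\infty}^s\rho^2G,\qquad\text{so that}\quad b'+2ab=a-G .
\]
By \eqref{a} and l'H\^opital's rule, $b\to\frac12(1-\lambda/\kappa)>0$ and $b'\to0$ as $s\to-\infty$. For $s\ge\vth$ we have $b'+ab=-G$. In particular $b$ and $b'$ are bounded.

\begin{lem}\label{lem:stab}
Let $u$ be a positive stable solution and set $\cR:=\rho^2\big[(ab'-a'-g)q^2+2b|D^2z|^2\big]$. For every $\xi\in C_c^\infty(\RR^N)$,
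\begin{equation}\label{S}
\int(gP+\cR)\xi^2\le\int\rho^2|\nabla\xi|^2-\int P\big[2(b'+ab)\nabla z\cdot\nabla\xi^2+b\Delta\xi^2\big].
\end{equation}
Moreover, there are $c>0$ and $K_0\ge\vth$, depending on $g$, such that for $K\ge K_0$
\begin{equation}\label{R}
\cR\ge\begin{cases}
c\rho^2|D^2z|^2&\text{in }\{z<-K\},\\
-C_K\,q^{3/2}&\text{in }\{|z|\le K\},\\
-gP^2-C|D^2u|^2&\text{in }\{z>K\}.
\end{cases}
\end{equation}
\end{lem}

\begin{proof}
By \eqref{z}, $\Delta(\rho(z))-f'(u)\rho=-a'\rho q$. Therefore
\[
0\le Q(\rho\xi)=\int\rho^2|\nabla\xi|^2+a'P\xi^2 .
\]
On the other hand, $\int\rho^2q\,\cD(b\xi^2)=\int\rho^2b\xi^2\,\cD q$, and $\cD(b(z))=(b''+2ab')(1-q)+ab'q$. With \eqref{z}, this gives
\[
\int\Big(P\big[(b'+2ab)'(1-q)+ab'q\big]+2b\rho^2|D^2z|^2\Big)\xi^2=-\int P\big[2(b'+ab)\nabla z\cdot\nabla\xi^2+b\Delta\xi^2\big].
\]
Since $(b'+2ab)'=a'+g$, the left side equals $\int(a'P+gP+\cR)\xi^2$. This proves \eqref{S}.

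For very negative $z$ we have $b\ge c$ and $q^2=(\Delta z/a)^2\le C|D^2z|^2$, while $ab'-a'-g\to0$. This gives the first line of \eqref{R}. The second follows from \eqref{hess}, and the third from \eqref{a}.
\end{proof}

In the rest of the section $u$ is a nonconstant stable solution and $3\le N\le6$.

\begin{lem}\label{lem:layer}
For all $K>0$, $x\in\RR^N$ and $R\ge1$,
\[
\int_{B_R(x)\cap\{|z|\le K\}}P\le C_KR^{N-2},\qquad\int_{B_R(x)}\rho^2|D^2z|^2\le CR^{N-2}.
\]
\end{lem}

\begin{proof}
We use Lemma \ref{lem:stab} with $g(s)=\kappa/(4\cosh s)$ and a standard cutoff $\xi$ between $B_R(x)$ and $B_{2R}(x)$. By Corollary \ref{cor:bd}(i), we can fix $K_1\ge K_0$ with $P\le\frac12$ in $\{z>K_1\}$. In $\{|z|\le K_1\}$ we have $C_{K_1}q^{3/2}\le\frac12gP+C\one_{\{P\ge\delta\}}$ for some $\delta>0$. By \eqref{R}, \eqref{A} and Corollary \ref{cor:bd}(iii), the left side of \eqref{S} is at least
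\[
\frac12\int gP\xi^2+c\int_{\{z<-K_1\}}\rho^2|D^2z|^2\xi^2-CR^{N-2}.
\]
On the right side of \eqref{S}, only the term with $b'+ab$ is not obviously $O(R^{N-2})$. In $\{z\le0\}$ we have $P\le\Phi(u)\le Cf(u)$, so this region contributes $O(R^{N-2})$ by \eqref{mass}. In $\{z>0\}$ we have $|b'+ab|^2\le Cg$, so this region contributes at most $\frac14\int gP\xi^2+CR^{N-2}$.

Since $g>0$, this proves the first bound for every $K$. It also proves the second bound in $\{z<-K_1\}$. In $\{|z|\le K_1\}$ the second bound follows from the first and \eqref{hess}, and in $\{z>K_1\}$ it follows from \eqref{A}.
\end{proof}

We now propagate this bound away from the interface. From here on, $\gamma:=9/16$.

\begin{prop}\label{prop:decay}
If $u(x_0)\le\vth$ and $R\ge1$, then
\begin{equation}\label{weighted}
\int_{B_R(x_0)\cap\{u\ge\vth\}}Pu^{-5/4}\le CR^{N-2}.
\end{equation}
Moreover,
\begin{equation}\label{pointwise}
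P\le Cu^{-3/4}\qquad\text{and}\qquad|D^2u|\le Cu^{-1-\gamma}\qquad\text{in }\{u\ge\vth\}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: A barrier.} Let $r:=(R^2+|x-x_0|^2)^{1/2}$ and $\zeta:=u^{3/4}r^{1-N}$. Since $\Delta r^{1-N}\le(N-1)r^{-1-N}$, in $\{u>\vth\}$ we have
\[
\frac{u^2\Delta\zeta}\zeta\le-\frac3{16}|\nabla u|^2+(N-1)\frac u{r^2}\Big(u-\frac32(x-x_0)\cdot\nabla u\Big).
\]
We claim that for some $M>\vth$, independent of $x_0$ and $R$,
\begin{equation}\label{barrier}
\Delta\zeta\le-\frac{\zeta}{8u^2}\qquad\text{and}\qquad\Delta P\ge-\frac P{16u^2}\qquad\text{in }\{u\ge M\}.
\end{equation}
The second inequality follows from \eqref{dP}, \eqref{hess} and Corollary \ref{cor:bd}(i). For the first, consider any sequence of triples $(x,x_0,R)$ with $u(x)\to\infty$. Then $|\nabla u(x)|\to1$ and $|x-x_0|\to\infty$. Passing to a subsequence, $u(x)/|x-x_0|$ converges. If the limit is zero, the last term above tends to zero. If it is positive, we blow down with centres $x_0$ and radii $|x-x_0|$. The limit $U$ is flat, hence convex, and $U(0)=0$. So $y\cdot\nabla U(y)\ge U(y)$ in $\{U>0\}$, and the last term is eventually negative. This proves \eqref{barrier}.

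\smallskip
\emph{Step 2.} Let $0\le\mu\le1$ be smooth, with $\mu=0$ on $[0,M]$ and $\mu=1$ on $[2M,\infty)$. Let $\eta$ be a cutoff between $B_\Lambda(x_0)$ and $B_{2\Lambda}(x_0)$, with $\Lambda\ge R$. We multiply the second inequality in \eqref{barrier} by $\zeta\mu(u)\eta$, integrate by parts twice, and use the first. Since $u\le Cr$ and $|\nabla\zeta|\le C\zeta/u$, we obtain
\[
\frac1{16}\int\frac{P\zeta}{u^2}\,\mu(u)\eta\le C\int_{\{M\le u\le2M\}}Pr^{1-N}+C\Lambda^{-N}\int_{B_{2\Lambda}(x_0)}P .
\]
The last term tends to zero as $\Lambda\to\infty$, by Corollary \ref{cor:bd}(i). The preceding one is at most $C/R$, by Lemma \ref{lem:layer} and a dyadic decomposition. This proves \eqref{weighted} in $\{u\ge2M\}$, and Lemma \ref{lem:layer} covers the rest.

Finally, let $t:=u(x)$ be large. By Corollary \ref{cor:bd}(ii) we can use \eqref{weighted} with $x_0\in B_{2t}(x)$ and $R=3t$. With the last assertion of Lemma \ref{lem:hess}, this gives $P(x)\,t^{N-5/4}\le Ct^{N-2}$. This is the first bound in \eqref{pointwise}. The second then follows from \eqref{hess}.
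\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:mono}}\label{sec:proof}

We will repeatedly use the following consequence of a dyadic decomposition. If $\varphi\ge0$ and $0<m<k$, then
\begin{equation}\label{dyadic}
\int_{B_R}\varphi=o(R^m)\quad\Longrightarrow\quad\int\varphi\,(1+|x|/R)^{-k}=o(R^m)\qquad\text{as }R\to\infty,
\end{equation}
and likewise with $O$ in place of $o$. We write $x=(x',x_N)$. We denote by $\Pi(x'):=c_N(1+|x'|^2)^{-N/2}$, with $c_N:=2/|\Sf^{N-1}|$, the Poisson kernel of the half-space, so that $\int\Pi=1$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Adding variables if necessary, we may assume $3\le N\le6$. Suppose that $u$ is stable and not trivial. After a translation, $0<u(0)\le\vth$. A blow-down centred at the origin is flat by Proposition \ref{prop:bd}, and it is nonzero by Lemma \ref{lem:dens}. Its limit at infinity is again a blow-down centred at the origin, and after a rotation it is $(x_N)_+$ or $|x_N|$. Proposition \ref{prop:flat} excludes the first case. Hence
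\begin{equation}\label{wedge}
u(r_jx)/r_j\to|x_N|\qquad\text{for some }r_j\to\infty .
\end{equation}
We shall prove both inequalities in \eqref{twosided}.

\smallskip
\emph{Step 1: The two sheets.} Let $u(x)\ge M$, with $M>\vth$ large, and let $X(s)$ solve $\dot X=\nabla u(X)$, $X(0)=x$. By \eqref{pointwise}, $u(X(s))\ge u(x)+s/2$, and $\nabla u(X(s))$ converges as $s\to\infty$ to a unit vector $e$ with $|\nabla u(x)-e|\le Cu(x)^{-\gamma}$. Then $X(s)/s\to e$ and $u(X(s))/s\to1$, so $u(se)/s\to1$. By \eqref{wedge}, $e=\pm e_N$. After enlarging $M$, the set $\{u\ge M\}$ is therefore the union of two disjoint closed sets $\Omega^\pm$, with
\begin{equation}\label{grad}
|\nabla u\mp e_N|\le Cu^{-\gamma}\le\tfrac12\qquad\text{in }\Omega^\pm .
\end{equation}
The ray from a point of $\Omega^\pm$ in the direction $\pm e_N$ stays in $\Omega^\pm$. By \eqref{wedge}, every vertical line meets both sets. So there are functions $y_-<y_+$ on $\RR^{N-1}$ such that
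\[
\Omega^+=\{x_N\ge y_+(x')\},\qquad\Omega^-=\{x_N\le y_-(x')\},\qquad u(x',y_\pm(x'))=M .
\]
We claim that
\begin{equation}\label{height}
|u\mp x_N|\le C(1+|x|)^{1-\gamma}\qquad\text{in }\Omega^\pm .
\end{equation}
On the $x_N$-axis this follows by integrating \eqref{grad}. Let $x\in\Omega^+$ with $r:=|x|$ large. Since $u$ is $1$-Lipschitz, $u\ge r/2$ on the segment from $2re_N$ to $(x',2r)$, which therefore lies in $\Omega^+$. Integrating \eqref{grad} along this segment, and then vertically down to $x$, gives \eqref{height}. The case of $\Omega^-$ is the same.

It follows from \eqref{height} that
\begin{equation}\label{height2}
|y_\pm(x')|\le C(1+|x'|)^{1-\gamma},\qquad\big|u-|x_N|\big|\le C(1+|x|)^{1-\gamma}\quad\text{in }\RR^N .
\end{equation}

\smallskip
\emph{Step 2: Negligible terms.} We show that, for every $K$, as $R\to\infty$,
\begin{equation}\label{small}
\int_{B_R\cap\{|z|\le K\}}q^{3/2}+\int_{B_R\cap\{u\ge\vth\}}u|D^2u|^2=o(R^{N-2}),\qquad\int_{B_R\cap\{z\le K\}}P=o(R^{N-1}).
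\end{equation}
By \eqref{height2}, $u(R\,\cdot)/R\to|x_N|$ locally uniformly, hence in $H^1_{\rm loc}$. So $\int_{B_R}|\nabla_Eu|^2=o(R^N)$ for $E=e_N^\perp$. By Corollary \ref{cor:bd}(iii), the set $\{|z|\le K,\ P\ge\delta\}\cap B_R$ has measure $o(R^{N-2})$ for each $\delta>0$. The rest of the first integral is at most $C_K\sqrt\delta\,R^{N-2}$, by Lemma \ref{lem:layer}. So the first integral is $o(R^{N-2})$.

By \eqref{hess}, the same is true of the part of the second integral where $u\le L$, for any $L$. Where $u>L$, \eqref{hess} and \eqref{pointwise} give $u|D^2u|^2\le CP^{3/2}/u\le CL^{-1/8}Pu^{-5/4}$. We apply \eqref{weighted} and let $L\to\infty$.

In the third integral, the region $\{-L\le z\le K\}$ contributes $O(R^{N-2})$. In $\{z<-L\}$ we have $P\le Cv(-L)f(u)$. We apply \eqref{mass} and let $L\to\infty$.

\smallskip
\emph{Step 3: Stability with the sharp constant.} Fix $0\le g\in C_c^\infty((\vth,\infty))$ with $0<\lambda=\int g<\kappa$. For $\epsilon>0$ let
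\[
\xi_\epsilon(x):=\sqrt{c_N}\,\Big(1+|x|^2+2\sqrt{x_N^2+\epsilon^2}-2\epsilon\Big)^{-N/4}.
\]
Then $|D^i\xi_\epsilon^2|\le C_\epsilon(1+|x|)^{-N-i}$ for $i\le2$. By Lemma \ref{lem:layer}, $\int_{B_R}gP+|\cR|=O(R^{N-2})$. So, by truncation and dominated convergence, we may take $\xi=\xi_\epsilon(\cdot/R)$ in \eqref{S}.

Choose $K\ge K_0$ so large that $g=b'+ab=0$ on $[K,\infty)$. By \eqref{R}, \eqref{small} and \eqref{dyadic}, $\int\cR\xi^2\ge-o(R^{N-2})$. By \eqref{small}, Corollary \ref{cor:bd}(i) and \eqref{dyadic}, the last integral in \eqref{S} is $o(R^{N-2})$. Hence
\begin{equation}\label{sharp}
\limsup_{R\to\infty}R^{2-N}\int gP\,\xi_\epsilon^2(x/R)\le\int_{\RR^N}|\nabla\xi_\epsilon|^2 .
\end{equation}
As $\epsilon\to0$, $\xi_\epsilon$ tends to $\sqrt{c_N}\,|(x',1+|x_N|)|^{-N/2}$, and by dominated convergence
\begin{equation}\label{N4}
\int_{\RR^N}|\nabla\xi_\epsilon|^2\to\frac{N^2c_N}2\int_{\{x_N>1\}}|x|^{-N-2}=\frac{N^2c_N}4\int_{\RR^{N-1}}(1+|x'|^2)^{-\frac{N+2}2}=\frac N4 .
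\end{equation}
The last equality follows by differentiating $c_N\int(y^2+|x'|^2)^{-N/2}dx'=1/y$ at $y=1$.

\smallskip
\emph{Step 4: The upper bound.} Let $0\le\psi\in C_c^\infty(B_{1/2})$ be radial, with $\int\psi=1$. The Newtonian potential of $\psi(\cdot-e_N)-\psi(\cdot+e_N)$ is smooth and odd in $x_N$. So it equals $x_N\phi$ for a smooth function $\phi$, and
\[
-\Delta(x_N\phi)=\psi(\cdot-e_N)-\psi(\cdot+e_N).
\]
Outside the balls $B_{1/2}(\pm e_N)$ it coincides with the potential of two point charges, which gives
\[
\phi(x)=\frac{c_N}2\int_{-1}^1(1+|x|^2+2tx_N)^{-N/2}\,dt .
\]
Thus $|D^i\phi|\le C(1+|x|)^{-N-i}$ for $i\le2$. Put $\phi_R:=\phi(\cdot/R)$. On the support of $g(u)$ we have $|x_N|\le C(1+|x|)^{1-\gamma}$ by \eqref{height2}, and so $\phi_R=(1+O(R^{-\gamma}))\,\xi_\epsilon^2(\cdot/R)$ there. From \eqref{sharp} and \eqref{N4},
\begin{equation}\label{sharp2}
\limsup_{R\to\infty}R^{2-N}\int gP|\nabla u|^2\phi_R\le\frac N4 .
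\end{equation}

Let $T(s):=\int_{-\infty}^s(s-t)g(t)\,dt$. Then $T$ vanishes near $(-\infty,\vth]$, and $T(s)-\lambda s$ is constant for large $s$. Let $\Psi_R(x):=\psi(x/R-e_N)+\psi(x/R+e_N)$. For large $R$ we have $B_{R/2}(\pm Re_N)\subset\Omega^\pm$, so $\pm\Delta(x_N\phi_R)=-\Psi_R/R$ in $\Omega^\pm$. We compute
\[
\Delta\big(T(u)\phi_R\big)=g|\nabla u|^2\phi_R+2T'(u)\nabla u\cdot\nabla\phi_R+T(u)\Delta\phi_R=:g|\nabla u|^2\phi_R-\frac\lambda R\Psi_R+\mathrm{Err}.
\]
The error vanishes in $\{u<\vth\}$. In $\Omega^\pm$ it equals $2(T'(u)\nabla u\mp\lambda e_N)\cdot\nabla\phi_R+(T(u)\mp\lambda x_N)\Delta\phi_R$. In $\{\vth\le u<M\}$ it is bounded by $C(|\nabla\phi_R|+|\Delta\phi_R|)$. Using \eqref{grad}, \eqref{height} and $u\le C(R+|x|)$, we find that in $\{u\ge\vth\}$
\[
|\mathrm{Err}|\le\frac{Cu^{-\gamma}}{R+|x|}\,(1+|x|/R)^{-N}\le CR^{1/4-\gamma}\,u^{-5/4}(1+|x|/R)^{-N}.
\]
By \eqref{weighted} and \eqref{dyadic}, $\int P|\mathrm{Err}|=o(R^{N-2})$. On the other hand, by \eqref{dP}, \eqref{small} and \eqref{dyadic},
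\[
\int P\,\Delta\big(T(u)\phi_R\big)=-2\int T(u)\phi_R|D^2u|^2=o(R^{N-2}).
\]
Here the integration by parts is justified by a cutoff at radius $\Lambda\to\infty$, which produces an error $O(R^N/\Lambda)$. Combining these facts with \eqref{sharp2} and letting $\lambda\uparrow\kappa$, we obtain
\begin{equation}\label{far}
\limsup_{R\to\infty}R^{1-N}\int P\,\Psi_R\le\frac N{4\kappa}.
\end{equation}

Now define, for $y>0$,
\[
F(x',y):=2y-u(x',y)-u(x',-y).
\]
In $\Omega^\pm$ the function $1\mp\partial_Nu=\frac12P+\frac12|\nabla u\mp e_N|^2$ is harmonic. By the mean value property and \eqref{grad},
\[
\partial_yF(0,R)=\frac1{2R^N}\int P\,\Psi_R+O(R^{-2\gamma}).
\]
Since $2\gamma>1$, \eqref{far} gives
\begin{equation}\label{upper}
\limsup_{R\to\infty}\frac{F(0,R)}{\log R}\le\frac N{8\kappa}.
\end{equation}

\smallskip
\emph{Step 5: The lower bound.} Let $\ell:=y_+-y_-$ and $\Pi_R:=R^{1-N}\Pi(\cdot/R)$. The function $F$ is superharmonic, and it grows sublinearly by \eqref{height2}. The maximum principle in the half-space $\{y>R\}$ gives
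\[
F(0,2R)\ge\int\Pi_R(x')F(x',R)\,dx' .
\]
If $|x'|\le R^2$ and $R$ is large, then $|y_\pm(x')|\le R$ by \eqref{height2}. As $u$ is $1$-Lipschitz, this implies $F(x',R)\ge\ell(x')-2M$. If $|x'|>R^2$, then $|F(x',R)|+\ell(x')\le C|x'|^{1-\gamma}$, and the integral of this against $\Pi_R$ is $O(R^{1-2\gamma})$. Therefore
\begin{equation}\label{Fl}
F(0,2R)\ge\int\Pi_R\,\ell-C .
\end{equation}

Let $J(x'):=\int_{y_-(x')}^{y_+(x')}\rho^2|D^2z|^2\,dx_N$. By Lemma \ref{lem:layer} and \eqref{height2}, $\int_{\{|x'|<R\}}J\le CR^{N-2}$ for $R\ge1$. By \eqref{dyadic}, $\int\Pi_RJ\le C/R$.

Consider the vertical segment from $(x',y_-)$ to $(x',y_+)$. At its endpoints $z=M$, and $z$ is $1$-Lipschitz, so $z\ge M-\ell/2$ on it. By \eqref{grad}, $\partial_Nz$ increases by at least $1$ along it. The Cauchy--Schwarz inequality gives
\[
1\le\ell\,\rho(M-\ell/2)^{-2}J .
\]
Fix $\kappa'>\kappa$. Since $(\log\rho)'=a\to\kappa$ at $-\infty$, we deduce $e^{-\kappa'\ell}\le CJ$. By Jensen's inequality,
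\[
\exp\Big(-\kappa'\int\Pi_R\,\ell\Big)\le\int\Pi_R\,e^{-\kappa'\ell}\le\frac CR .
\]
We insert this in \eqref{Fl} and let $\kappa'\downarrow\kappa$, to get
\[
\liminf_{R\to\infty}\frac{F(0,R)}{\log R}\ge\frac1\kappa .
\]
Since $N<8$, this contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mono}]
The solution is stable, so only $N=7$ needs an argument. We first show that $u$ is a minimizer, by the method of \cite{AAC,JM}. Let $\underline u<u<\overline u$ be the limits of $u$ as $x_N\to\mp\infty$. By \eqref{mass}, either $\overline u\equiv\infty$ or $\overline u$ is finite everywhere. A finite limit is a stable solution in $\RR^6$, and so it is trivial by Theorem \ref{thm:main}. Moreover $\underline u$ is not a constant $\ge\vth$, since $u$ is not harmonic.

Let $w$ minimize $\EE$ in a ball $B$ with the boundary values of $u$. Then $w$ is positive and satisfies $\Delta w=f(w)$. We claim that $\underline u<w<\overline u$ in $\overline B$. For a limit equal to $0$ or $\infty$ this is clear, and for a constant $\overline u$ it holds because $w$ is subharmonic. If a limit is a planar front, we slide its translates in from infinity and use the strong maximum principle. By the claim, $u(\cdot+se_N)$ lies below $w$ for very negative $s$, and above $w$ for very large $s$. Sliding $s$ to $0$ from both sides gives $w=u$.

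By \cite[Proposition 1.5]{AS}, some sequence $u(R_k\,\cdot)/R_k$ converges uniformly in $B_1$ to a nonzero $1$-homogeneous minimizer $U$ of $\int|\nabla U|^2+\one_{\{U>0\}}$. Clearly $\partial_NU\ge0$. By Theorem \ref{thm:bern}(i) and dimension reduction \cite{W1}, $U$ is classical away from the origin. Each component of $\Sigma:=\{U>0\}\cap\Sf^{N-1}$ has first Dirichlet eigenvalue $N-1$. By the Faber--Krahn inequality it fills at least half of the sphere, so $\Sigma$ is connected.

Each $\partial_iU$ is harmonic on $\Sigma$, and $\partial_\nu\partial_iU=-H\partial_iU$ on $\partial\Sigma$. Also $H\ge0$, because $|\nabla U|\le1$. The divergence theorem gives $\int_{\partial\Sigma}H\partial_NU=0$, so $H\partial_NU\equiv0$ on $\partial\Sigma$. Hence $\partial_NU$ has zero Neumann data and is constant on $\Sigma$. If the constant is positive, then $H\equiv0$ and all the $\partial_iU$ are constant on $\Sigma$. If it is zero, then $U$ does not depend on $x_N$, and Theorem \ref{thm:bern}(i) applies in $\RR^6$. In both cases $U=(e\cdot x)_+$, and Proposition \ref{prop:flat} concludes the proof.
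\end{proof}

\end{document}
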